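\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\main}{\mathrm{main}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
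\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\ee}{{\mathsf e}}
\newcommand{\ff}{{\mathsf f}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\tG}{\tilde G}
\newcommand{\tH}{\tilde H}
\newcommand{\tX}{\tilde X}
\newcommand{\tnu}{\tilde\nu}
\newcommand{\tLambda}{\tilde\Lambda}

\begin{document}

\title{Moduli of stable spherical varieties in arbitrary characteristic}
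\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, Alexeev and Brion compactified the moduli of
spherical varieties over a projective space. Their moduli space is
projective, its components are rational, and its main part contains only
finitely many polarized varieties. We extend this space, with projective
connected components, to split reductive groups over any Noetherian ring.
Over an algebraically closed field of characteristic $p\ge5$, we prove that
the main part still contains only finitely many polarized varieties and has
rational components; the stabilizers need not be smooth. Both statements fail
for $p=2$ and for $p=3$, where every irreducible variety is dominated, up to
a Frobenius twist, by a component of some main part.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field
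$k$, and $V$ a finite-dimensional $G$-module. A \emph{spherical variety over}
$\bP(V)$ is a spherical $G$-variety $X$ together with a finite equivariant
morphism $f:X\to\bP(V)$. In characteristic zero, Alexeev and Brion \cite{AB2}
built a projective moduli space for these pairs and their stable
degenerations. They showed that its irreducible components are rational, and
that its \emph{main part}, the closure of the locus of spherical varieties,
consists of finitely many orbits of $\Aut^G\bP(V)$. The latter amounts to
saying that only finitely many polarized $G$-varieties $(X,f^*\cO(1))$ occur
in the main part. In other characteristics they treated only tori, following
\cite{Al}.

The purpose of this article is to determine, for each characteristic, which
parts of their theorem hold for all reductive groups. We make no assumption
of smoothness on stabilizers or of semi-simplicity on modules. Our moduli
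space $M_{\bP(V)}$ parametrizes all reduced, connected, multiplicity-free
$G$-schemes finite over $\bP(V)$. In characteristic zero, the spaces of
\cite{AB2} are unions of connected components of it. The first result
(Theorem \ref{projective} and Lemma \ref{bounded}) is:

\smallskip\noindent
\emph{For a split reductive group over any Noetherian ring, the connected
components of $M_{\bP(V)}$ are projective schemes, and only finitely many of
them contain spherical varieties.}

\smallskip
The main result (Theorems \ref{finite} and \ref{rational}, Section
\ref{ex:subgroups} and Theorem \ref{murphy}) concerns an algebraically closed
field of characteristic $p$:

\smallskip\noindent
\emph{If $p\ge5$, then the spherical varieties over $\bP(V)$ and their stable
limits fall into finitely many isomorphism classes of polarized
$G$-varieties, and every irreducible component of the main part is rational.
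If $p=2$ or $p=3$, then both assertions are false for suitable $G$ and $V$;
in fact, every irreducible variety has a Frobenius twist which is dominated
by a component of some main part.}

\smallskip
For $p\ge 5$ we deduce that only finitely many polarized spherical varieties
have their moment polytope in a given bounded set, and that only finitely
many affine spherical varieties have a given weight monoid (Corollary
\ref{polytopes}). In characteristic zero these statements are due to
\cite{AB1,AB2}; see also \cite{ACF}.

Our formulation differs from that of \cite{AB2} in two respects: we count
polarized varieties rather than orbits, and we claim rationality only for the
main part. Both changes are necessary in \emph{every} positive
characteristic (Remark \ref{orbits} and Theorem \ref{murphy}). The finiteness
of orbits does hold when $p\ge5$ and $V$ is semi-simple.

The properness of $M_{\bP(V)}$ is deduced from that of the moduli of
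branchvarieties, due to Alexeev and Knutson \cite{AK}. Projectivity was left
open there; for equidimensional branchvarieties in characteristic zero it is
proved in \cite{HHJR}. We obtain it in our setting by mapping to a product of
projective spaces and showing that a determinant bundle is anti-ample on the
fibers, much as in Deopurkar's work on Hurwitz spaces \cite{De}.

Finiteness is the heart of the matter. The proof in \cite{AB1,AB2} rests on a
vanishing theorem which is not available in characteristic $p$. There,
rigidity was known for complete homogeneous spaces (see \cite{We,BMS}), for
smooth stabilizers in rank one \cite{Kn2}, and for horospherical spaces
\cite{MT}. We proceed in two steps. For smooth stabilizers, we introduce a
variety of structure constants with a torus action, as a substitute for the
moduli scheme of \cite{AB1}. Knop's theorem on the angles of valuation cones
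\cite{Kn2}, and an argument on acute-angled polyhedra going back to Coxeter
\cite{Co}, show that this torus has finitely many orbits. The non-reduced
structures on a given smooth subgroup form projective schemes, and we prove
that these are finite by a horospherical contraction, in the spirit of
\cite{Po,Gr}.

The horospherical subgroups are described by Maccan and Terpereau \cite{MT}.
Their theorem is stated for $p\ge3$, but the example in Section
\ref{ex:subgroups} shows that $\SL(3)$ in characteristic $3$ must be excluded.
We therefore give a direct proof of what we need for $p\ge5$. The same example
leads to our non-rational components. Their construction encodes equations in
a module, an idea familiar from the universality of quiver Grassmannians
\cite{Re}.

Our finiteness proofs give no explicit bounds. We also leave open the
question of which individual groups satisfy finiteness when $p=2$ or $3$.

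\section{Varieties with reductive group action}

\subsection{Preliminaries}

Unless a base ring is specified, we work over an algebraically closed field
$k$ of characteristic $p$. As in \cite{AB2}, varieties are reduced and
connected, but may be reducible. A \emph{subgroup} is a closed subgroup scheme
$H$, and $H^\circ$ denotes the neutral component of $H_{\red}$. Stabilizers
and normalizers are taken in the sense of schemes.

Let $G$ be a connected reductive group with opposite Borel subgroups $B=TU$
and $B^-=TU^-$. Let $\Lambda$ be the character group of $T$, and fix a scalar
product on $\Lambda_\bQ$ invariant under the Weyl group. By an
\emph{eigenvector} we mean a non-zero $B$-eigenvector. The eigenvectors of
weight $\lambda$ in a $G$-module $V$ correspond to the non-zero $G$-maps from
the Weyl module $\Delta(\lambda)$ to $V$. Moreover, by \cite{Gr},
\begin{equation}\label{hull}
\dim V\le\sum_\lambda \dim V^U_\lambda\cdot\dim\Delta(\lambda).
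\end{equation}

The following two properties replace complete reducibility. They hold for a
split reductive group over any ring $A$, and follow from the corresponding
results of \cite{FvdK} on $G$-invariants, since $R^U=(R\otimes A[G]^U)^G$.

\smallskip\noindent
(P1) If $R\to R'$ is a surjective morphism of commutative $G$-algebras, then
every element of $R'^U$ has a power in the image of $R^U$.

\smallskip\noindent
(P2) If $A$ is Noetherian and $R$ is finitely generated, then so is $R^U$. If
in addition $R\to R'$ is finite, then so is $R^U\to R'^U$.

\smallskip
A reduced $G$-algebra over $k$, or its spectrum, is \emph{multiplicity-free}
if any two eigenvectors of the same weight are proportional. For an
irreducible affine variety, this means that $B$ has a dense orbit.

\begin{lemma}\label{basic}
Let $R$ be a finitely generated $G$-algebra over $k$.

\smallskip\noindent
(i) Any $G$-stable radical ideal $I$ is the radical of the ideal generated by
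$G\cdot I^U$.

\smallskip\noindent
(ii) $R$ is finite over the subalgebra generated by the $G$-translates of any
set of generators of $R^U$.

\smallskip\noindent
(iii) If $R$ is reduced and any two eigenvectors of the same weight have
proportional powers, then $R$ is multiplicity-free. In particular, reduced
quotients of multiplicity-free algebras are multiplicity-free.
\end{lemma}

\begin{proof}
(i) Let $J$ be this radical. If $J\ne I$, then $I/J$ contains an eigenvector.
By (P1) some power of it lifts to $I^U\subseteq J$, which is absurd as $R/J$
is reduced.

(ii) is a theorem of Grosshans \cite{Gr}.

(iii) All eigenvectors of a given weight have the same zero set. If two of
them were independent, some combination would vanish at a point outside this
set. The last assertion follows by (P1).
\end{proof}

Thus every irreducible $G$-subvariety of a multiplicity-free affine variety has
a dense orbit, and there are only finitely many $G$-orbits.

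A normal $G$-variety $X$ is \emph{spherical} if $B$ has a dense orbit, and a
subgroup $H$ is spherical if $G/H$ is. The weights of the eigenvectors in
$k(X)$ form a lattice $\Lambda(X)$, whose rank is the \emph{rank} of $X$.
Restriction to eigenvectors identifies the $G$-invariant rational valuations
of $k(X)$ with a polyhedral cone $\cV(X)$ spanning $\Hom(\Lambda(X),\bQ)$, see
\cite{Kn1}. The outer normals of its facets are the \emph{spherical roots}. We
will use two results of Knop \cite[Sections 2 and 4]{Kn2}.

\begin{theorem}[Knop]\label{knop}
(i) If $p\ne2$, then $\cV(X)$ is a chamber of a finite group generated by
orthogonal reflections. In particular, $(\sigma,\sigma')\le0$ for any two
distinct spherical roots.

\smallskip\noindent
(ii) A smooth spherical subgroup $H$ such that $G/H$ has rank one is
parabolically induced, either from a finite subgroup of $\bG_m$, or from a
subgroup of a semi-simple group whose image in the adjoint group belongs to an
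explicit countable list. In particular, the groups $H^\circ$ form countably
many conjugacy classes.
\end{theorem}

\subsection{Polarized varieties}

A \emph{polarized $G$-variety} $(X,L)$ is a projective $G$-variety with an
ample $G$-linearized invertible sheaf. The group $\tG=\bG_m\times G$, with
weight group $\tLambda=\bZ\times\Lambda$, acts on the section ring
$R(X,L)=\bigoplus_{n\ge0}H^0(X,L^n)$ and on the cone $\tX=\Spec R(X,L)$. We
say that $(X,L)$ is multiplicity-free if $\tX$ is. Let $\Sigma(X,L)$ be the set
of $\tnu\in\tLambda$ such that some positive multiple of $\tnu$ is a weight of
$R(X,L)^U$. For $X$ spherical, the \emph{moment polytope} is the closure of the
set of all $\nu/n$, where $(n,\nu)\in\Sigma(X,L)$ and $n>0$.

A \emph{$G$-variety over} $\bP(V)$ is a pair $(X,f)$ with $f:X\to\bP(V)$ finite
and equivariant. It is polarized by $L=f^*\cO(1)$.

\begin{lemma}\label{special}
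Let $O$ be a discrete valuation ring with algebraically closed residue field,
and $G$ a split reductive group over $O$. Let $(\cX,\cL)$ be a flat projective
family of polarized $G$-varieties over $O$. Then its two geometric fibers have
the same set $\Sigma$, and one is multiplicity-free if and only if the other
is.
\end{lemma}

\begin{proof}
Let $t$ be a uniformizer and $\cR=\bigoplus_n H^0(\cX,\cL^n)$. Then $\cR/t\cR$
embeds in the section ring of the special fiber, with equality in large
degrees. Each $\cR^U_{\tnu}$ is a saturated submodule of $\cR$, so
multiplicities can only increase on the special fiber. Conversely, by (P1),
every eigenvector on the special fiber has a power which lifts to an
eigenvector of $\cR$. Now apply Lemma \ref{basic}(iii).
\end{proof}

\section{Spherical subgroups}

In this section we show that for $p\ge5$ the spherical subgroups of $G$ form
countably many conjugacy classes. The statements about subgroups may be
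checked after extending the algebraically closed ground field, so we assume
that $k$ is uncountable. We put $O=k[[t]]$ and $K=k((t))$.

\subsection{Smooth subgroups}

Here we assume $p\ne2$. Fix dominant weights $\lambda_1,\dots,\lambda_r$,
generating a cone $C$ and spanning a subspace $\Xi$ of $\Lambda_\bQ$. Let
$E=\bigoplus_i\Delta(\lambda_i)^*$, and let $\varphi_i\in k[E]$ be a highest
weight vector of $\Delta(\lambda_i)$. For $s\in T$, denote by
$a(s)\in\GL(E)^G$ the map which multiplies the $i$-th summand by
$\lambda_i(s)$, and put $s*x=a(s)sx$.

If $u\in k[E]$ is an eigenvector of weight $\nu$ and multidegree $(n_i)$, then
$$
u(s*x)=\tau(s)u(x),\qquad\text{where }\tau=\sum_i n_i\lambda_i-\nu .
$$
Here $\tau$ is a sum of positive roots, and it vanishes only when $u$ is a
multiple of $\prod\varphi_i^{n_i}$. So $k[E]^U$ is generated by the
$\varphi_i$ and by multihomogeneous eigenvectors $u_1,\dots,u_m$ whose
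characters $\tau_1,\dots,\tau_m$ are non-zero. Let
$$
c=(u_1,\dots,u_m):E\to\bA^m,
$$
and let $T$ act on $\bA^m$ with weights $\tau_j$.

Denote by $\cZ$ the set of $x\in E$ such that $\varphi_i(x)=1$ for all $i$ and
the following equations hold on the orbit $Gx$:
\begin{equation}\label{equations}
\begin{aligned}
u&=0&&\text{for eigenvectors $u$ of weight outside $C$,}\\
u(x)\,u'&=u'(x)\,u&&\text{for eigenvectors $u,u'$ of the same weight.}
\end{aligned}
\end{equation}
This is a closed subset of $E$. Put $Z=c(\cZ)$ and $Y_x=\overline{Gx}$.

\begin{lemma}\label{constants}
(i) A point $x$ with all $\varphi_i(x)=1$ lies in $\cZ$ if and only if $Y_x$ is
multiplicity-free and all weights of $k[Y_x]^U$ lie in $C$. In particular,
$\cZ$ is stable under the action $*$, and $Z$ is $T$-stable.

\smallskip\noindent
(ii) For $x\in\cZ$, the point $c(x)$ determines $Y_x$, and $Y_x$ determines
$c(x)$ up to finitely many choices.
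\end{lemma}

\begin{proof}
Let $x\in\cZ$, and let $u$ be an eigenvector of weight $\nu\in C$. Write
$n\nu=\sum n_i\lambda_i$ with integers $n>0$, $n_i\ge0$. By (\ref{equations}),
\begin{equation}\label{monomial}
u^n=u(x)^n\prod_i\varphi_i^{n_i}\quad\text{on }Y_x,
\end{equation}
and any two monomials in the $\varphi_i$ of the same weight agree on $Y_x$.
With (P1) and Lemma \ref{basic}(iii), this gives one implication of (i); the
other is clear. Next, an eigenvector vanishes on $Y_x$ if and only if it
vanishes at $x$. So (ii) follows from Lemma \ref{basic}(i) and
(\ref{monomial}).
\end{proof}

\begin{lemma}\label{limit}
Let $x\in\cZ(K)$ be such that $c(x)\in O^m$, and let $\cY$ be the closure of
$G_Kx$ in $E_O$. Then the special fiber of $\cY$ contains a point $y\in\cZ$
such that $c(y)$ is the reduction of $c(x)$. In particular, $Z$ is closed.
\end{lemma}

\begin{proof}
For $u\in k[E]^U$ we have $u(x)\in O$; let $\epsilon(u)\in k$ be its reduction.
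Suppose that $\varphi=\prod\varphi_i$ vanishes on the special fiber. Then
$\varphi^n=tg$ for some $n$ and some $g\in O[\cY]^U$. By (P1), a power $g^N$
lifts to $O\otimes k[E]^U$. Evaluating at $x$ gives $t^{-N}\in O$, a
contradiction. So the special fiber contains a point $y$ with
$\varphi(y)\ne0$.

The equations (\ref{equations}) and (\ref{monomial}) have coefficients in $O$.
Hence they hold on $Gy$, with $\epsilon(u)$ in place of $u(x)$. It follows that
an eigenvector $u$ satisfies $u(y)\ne0$ if and only if $\epsilon(u)\ne0$, and
that the ratio $u(y)/\epsilon(u)$ then depends only on the weight of $u$. This
ratio is a homomorphism from a submonoid of $\Lambda$ to $k^*$, so it is given
by some $s\in T$. After replacing $y$ with $sy$, we have $u(y)=\epsilon(u)$ for
all $u$, which proves the first assertion. Finally, each point in the closure
of $Z$ is the reduction of some such $c(x)$.
\end{proof}

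For $z\in Z$, let $\cC(z)\subseteq\Xi$ be the cone generated by those $\tau_j$
such that $z_j\ne0$.

\begin{lemma}\label{cone}
For $x\in\cZ$, the cone $\cV(Gx)$ consists of the $v\in\Hom(\Xi,\bQ)$ which are
non-positive on $\cC(c(x))$. Hence every cone $\cC(z)$ is generated by linearly
independent vectors with pairwise non-positive scalar products.
\end{lemma}

\begin{proof}
By Lemma \ref{constants}, $\Lambda(Gx)$ spans $\Xi$. An invariant valuation $v$
is at least $v(\lambda_i)$ on the image of $\Delta(\lambda_i)$ in $k[Y_x]$. So
$v(\tau_j)\le0$ whenever $u_j$ is non-zero on $Y_x$.

Conversely, let $v$ be non-positive on $\cC(c(x))$. After scaling, $v$ is
induced by a cocharacter $\gamma$ of $T$. Let $\cY\subseteq E\times\bA^1$ be
the closure of the image of the immersion
$$
Y_x\times\bG_m\to E\times\bA^1,\qquad (y,t)\mapsto(a(\gamma(t))^{-1}y,t).
$$
Apply Lemma \ref{limit} to $\gamma(t)^{-1}*x$. It shows that the divisor $t=0$
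in $\cY$ has a component on which no $\varphi_i$ vanishes. A prime divisor
above it in the normalization gives a $G$-invariant valuation $w$ of
$k(Y_x)(t)$ such that $w(t)>0$ and $w(t^{-v(\lambda_i)}\varphi_i)=0$ for all
$i$. The restriction of $w/w(t)$ to $k(Y_x)$ induces $v$.

So $\cC(c(x))$ is generated by the spherical roots of $Gx$. These have pairwise
non-positive scalar products by Theorem \ref{knop}(i). Since they lie in an
open half-space, they are linearly independent.
\end{proof}

\begin{lemma}\label{rankone}
The points $z\in Z$ such that $\cC(z)$ is a ray form countably many $T$-orbits.
\end{lemma}

\begin{proof}
Let $x\in\cZ$ with $\cC(c(x))=\bQ_{\ge0}\sigma$, where $\sigma\in\Lambda$, and
put $T'=(\ker\sigma)^\circ$. Then $T'$ fixes $c(x)$. By Lemma
\ref{constants}(ii), the torus $a(T')$ stabilizes $Y_x$, and hence $Gx$. Let
$N$ be the smooth subgroup of those $g\in G$ such that $gx\in a(T')x$. Up to
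powers and scalars, the eigenvectors in $k(G/N)$ are the $a(T')$-invariant
Laurent monomials in the $\varphi_i$. Their weights span $\bQ\sigma$, so $G/N$
has rank one. Moreover, $G_x^\circ$ is normal in $N^\circ$ and the quotient is a
torus. By Theorem \ref{knop}(ii), there are countably many possibilities for
the conjugacy class of $H=G_x^\circ$.

Let $x'\in\cZ$ give the same class. Then we have dominant $G$-morphisms
$\pi:G/H\to Y_x$ and $\pi':G/H\to Y_{x'}$. As $G/H$ is spherical,
$\pi'^*\varphi_i=b_i\pi^*\varphi_i$ for some $b_i\in k^*$. Monomials of the same
weight agree on $Y_x$, and also on $Y_{x'}$. Hence there is $s\in T$ with
$b_i=\lambda_i(s)$ for all $i$. Since $\varphi_i$ generates
$\Delta(\lambda_i)$, we get $\pi'=a(s)\pi$ and $Y_{x'}=Y_{s*x}$. By Lemma
\ref{constants}(ii), this leaves finitely many choices for the orbit of
$c(x')$.
\end{proof}

\begin{proposition}\label{smooth}
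If $p\ne2$, then $Z$ consists of finitely many $T$-orbits. Moreover, the smooth
connected spherical subgroups of $G$ form countably many conjugacy classes.
\end{proposition}

\begin{proof}
It suffices to find a dense orbit in each irreducible closed $T$-stable subset
$Z'\ne\{0\}$ of $Z$. Let $J$ be the set of coordinates which are not
identically zero on $Z'$. The cone generated by the $\tau_j$, $j\in J$, is
$\cC(z)$ for general $z\in Z'$, so it has linearly independent generators
$\sigma_1,\dots,\sigma_d$. The general orbit has dimension $d$, and we must
show that $\dim Z'\le d$.

Let $q_i$ be the projection of $\bA^m$ which kills the coordinates with
$\tau_j\notin\bQ\sigma_i$. On $Z'$ it is the limit under a one-parameter
subgroup, so $q_i(Z')$ is a closed subset of $Z'$. Its orbits have dimension at
most one, and are countable in number by Lemma \ref{rankone}. Thus
$\dim q_i(Z')\le1$. Since $0\in Z'$, it is now enough to prove that any
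$z^0\in Z'$ killed by all the $q_i$ is zero.

Choose $z\in Z'(O)$ reducing to $z^0$, with $z_j\ne0$ for all $j\in J$. Consider
the polyhedron
$$
\Pi=\Big\{v\in\Hom\big(\textstyle\sum_i\bQ\sigma_i,\bQ\big)~\Big\vert~
v(\tau_j)\le\ord z_j\text{ for all }j\in J\Big\}.
$$
It contains $0$, has dimension $d$, and contains no line. Any $v\in\Pi$ is
induced by $\gamma/n$ for a cocharacter $\gamma$ and an integer $n>0$. The
limit $z^v$ of $\gamma(t)^{-1}z(t^n)$ at $t=0$ exists and lies in $Z'$. Its
non-zero coordinates correspond to the inequalities which are equalities at
$v$. Hence \emph{the normal cone of $\Pi$ at $v$ is $\cC(z^v)$}.

We claim that $\Pi$ has no bounded edge. Otherwise, by Lemma \ref{cone}, the
normal cones at its two ends have generators $\rho_1,\dots,\rho_{d-1},\rho$ and
$\rho_1,\dots,\rho_{d-1},\rho'$, with non-positive scalar products within each
list. The vectors $\rho,\rho'$ lie on opposite sides of the span of the
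$\rho_i$. After rescaling them we may write
$$
\rho+\rho'=\xi^+-\xi^-,
$$
where $\xi^+,\xi^-$ are non-negative combinations of disjoint sets of the
$\rho_i$. Then $0\ge(\rho+\rho',\xi^+)\ge(\xi^+,\xi^+)$, so that
$\rho+\rho'+\xi^-=0$. This is impossible, since all three terms are
non-negative combinations of simple roots and $\rho\ne0$.

By the claim, $\Pi$ has a single vertex. So it is a translate of the cone
$\{v\mid v(\sigma_i)\le0\text{ for all }i\}$, and each facet is cut out by an
inequality whose $\tau_j$ is proportional to some $\sigma_i$. These
inequalities are strict at $v=0$, because all $q_i(z^0)$ vanish. Thus $0$ is an
interior point of $\Pi$. Its normal cone $\cC(z^0)$ is zero, so $z^0=0$. This
proves the first assertion.

Now let $H$ be a smooth connected spherical subgroup. Embed $G/H$ in the
projectivization of a $G$-module, and let $Y$ be the affine cone over its
closure. This is a multiplicity-free $\tG$-variety. Choose eigenvectors
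generating $k[Y]^U$, of weights $\lambda_1,\dots,\lambda_r$, which take the
value $1$ at a point $y$ of the dense Borel orbit. They define a
$\tG$-morphism $Y\to E$, finite by Lemma \ref{basic}(ii). The image $x$ of $y$
lies in $\cZ$, and $\tG_x^\circ$ projects onto a conjugate of $H$. There are
countably many choices for the $\lambda_i$. For each of them, there are
finitely many possibilities for the $\tG$-variety $Y_x$ up to isomorphism, by
the first assertion for $\tG$ and Lemma \ref{constants}(ii).
\end{proof}

\subsection{Horospherical subgroups}

The next statement also follows from the description in \cite{MT}. For a
simple root $\alpha$, let $\ee_\alpha,\ff_\alpha,\hh_\alpha$ be the Chevalley
generators in the Lie algebra $\fg$.

\begin{lemma}\label{horo}
Assume $p\ge5$. There are only countably many subgroups $H$ containing $U$, and
$N_G(H)/H$ is diagonalizable for each of them.
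\end{lemma}

\begin{proof}
We first describe the Lie algebra $\fh\supseteq\fu$. As $p\ge5$, the bracket of
two root vectors is non-zero whenever the sum of the roots is a root. Let $I$ be
the set of simple roots $\alpha$ such that $\fh$ contains an element
$\xi\in\ft+\sum_{\beta\text{ simple}}k\ff_\beta$ with a non-zero
$\ff_\alpha$-component. Bracketing with $\ee_\alpha$ gives $\hh_\alpha\in\fh$ for
$\alpha\in I$. The span of these $\hh_\alpha$ acts on $\ft$ and on the lines
$k\ff_\beta$, $\beta\in I$, by pairwise distinct characters. Indeed, one of the
two Cartan integers of any pair of distinct simple roots is $0$ or $-1$, and
neither is congruent to $2$. So $\ff_\alpha\in\fh$ for all $\alpha\in I$, and
$\fh$ contains all root spaces of the standard parabolic subalgebra $\fp_I$.

The $\fu$-invariants in $\fg/\fp_I$ are spanned by root vectors. A non-simple
positive root outside $\bZ I$ is a sum of two positive roots, one of which is
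outside $\bZ I$. So these invariants are spanned by the $\ff_\beta$ with
$\beta\notin I$. By the definition of $I$, the image of $\fh$ in $\fg/\fp_I$
contains no non-zero invariant, and hence is zero. Thus $\fh$ is the sum of the
root spaces of $\fp_I$ and of a restricted subalgebra of $\ft$ containing the
$\hh_\alpha$, $\alpha\in I$. This leaves finitely many possibilities for $\fh$.

Each of them is normalized by the smooth parabolic subgroup $P_I$. For
$\beta\notin I$, the element $\ff_\beta$ does not normalize $\fh$, since
$[\ff_\beta,[\ff_\beta,\ee_\beta]]=-2\ff_\beta$. The Lie algebra of $N_G(\fh)$ is
$T$-stable, so it equals $\fp_I$ by the above description of invariants. Hence
$N_G(\fh)=P_I$, and $H\subseteq N_G(H)\subseteq P_I$.

If $P_I\ne G$, replace $G$ with its subquotient $P_I/R_u(P_I)$ and $H$ with its
image. This lowers the semi-simple rank. If $P_I=G$, then the Frobenius kernel
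$H_1$ of $H$ is normal in $G$; replace $(G,H)$ with $(G/H_1,H/H_1)$. Each step
involves finitely many choices, preserves $N_G(H)/H$, and allows one to recover
$H$ as a preimage. From some stage on, only steps of the second kind occur. At
that stage $H$ contains all Frobenius kernels of all root subgroups, and hence
the derived group of $G$. There are countably many such subgroups, and $G/H$ is
a torus for each.
\end{proof}

\subsection{Arbitrary subgroups}

Let $H$ be a spherical subgroup, conjugated so that $BH$ is open in $G$. Fix a
regular dominant cocharacter $\gamma$. The schematic closure $\cH$ of
$\gamma(t)H_K\gamma(t)^{-1}$ in $G_O$ is a flat subgroup scheme; let $H_0$ be
its special fiber. The quotient $G_O/\cH$ is a scheme by
\cite[Th\'eor\`eme 4.C]{An}, smooth and separated over $O$.

\begin{lemma}\label{contraction}
The group $H_0$ contains $U^-$.
\end{lemma}

\begin{proof}
Let $u\in U^-(k)$. Then $u(t)=\gamma(t)^{-1}u\gamma(t)$ lies in $U^-(O)$ and
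reduces to $1$. The orbit map $H_{\red}\to G/B$ has open image, hence is flat.
So there are a finite extension $O'$ of $O$ and a point $h\in H(O')$, reducing
to $1$, such that $h=u(t)b$ with $b\in B(O')$. As $b$ reduces to $1$, the point
$$
\gamma(t)h\gamma(t)^{-1}=u\cdot\gamma(t)b\gamma(t)^{-1}
$$
lies in $\cH(O')$ and reduces to $u$.
\end{proof}

\begin{theorem}\label{rigid}
Assume $p\ge5$.

\smallskip\noindent
(i) For every spherical subgroup $H$, the group scheme $N_G(H)/H$ is
diagonalizable.

\smallskip\noindent
(ii) The spherical subgroups of $G$ form countably many conjugacy classes.
\end{theorem}

\begin{proof}
(i) Put $N=N_G(H)$. Right translation by $N$ preserves the open $B$-orbit in
$G/H$. So $N\subseteq BH$, and $N/H$ is a quotient of $B\cap N$. It suffices to
show that the image of $U\cap N$ is trivial. If it is not, it contains a
subgroup $H'/H$ isomorphic to $\alpha_p$ or to $\bZ/p$.

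Define $\cH'$ and $H'_0$ as above. By flatness, $\cH$ is normal in $\cH'$, and
$\cH'/\cH$ is a flat commutative group scheme, closed in $G_O/\cH$. Its support
is a finite union of sections $\gamma(t)u\gamma(t)^{-1}$ with $u\in U(k)$. So it
is finite over $O$. Its special fiber $H'_0/H_0$ is diagonalizable, by Lemmas
\ref{horo} and \ref{contraction}. Hence its Cartier dual is \'etale over $O$.
This is a contradiction, since the duals of $\alpha_p$ and $\bZ/p$ are not
\'etale.

(ii) Proposition \ref{smooth} gives countably many classes of smooth connected
spherical subgroups. A diagonalizable group has countably many subgroups, so by
(i) the same holds for all smooth spherical subgroups. Fix such a group $H$ and
an integer $n$. We show that only finitely many subgroups $H'$ satisfy
$H'_{\red}=H$ and $\operatorname{length}(H'/H)=n$.

The $n$-th infinitesimal neighborhood of the base section of $G_O/\cH$ is finite
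over $O$. Its Hilbert scheme of subschemes of length $n$ is projective over
$O$. In it, consider the locus of subschemes whose preimage in $G$ is a
subgroup. This locus is constructible. It is stable under specialization,
because these preimages form a flat family. So it is closed. The $k$-points of
its special fiber are subgroups containing $H_0$, and are countable in number
by Lemmas \ref{horo} and \ref{contraction}. Thus the special fiber is finite.
By properness, so is the generic fiber. But distinct groups $H'$ give distinct
points $\gamma(t)H'_K\gamma(t)^{-1}$ of the generic fiber.
\end{proof}

\subsection{Examples}\label{ex:subgroups}

We show that Theorem \ref{rigid}(ii) fails in the two remaining
characteristics. Let
$$
G_0=\SL(2)\times\SL(2)\ \text{ if }p=2,\qquad G_0=\SL(3)\ \text{ if }p=3.
$$
In both cases, the simple roots and fundamental weights satisfy
\begin{equation}\label{coincidence}
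\alpha_1-\alpha_2=p(\omega_1-\omega_2).
\end{equation}
So $\alpha_1$ and $\alpha_2$ have the same differential. Hence, for $a\in k$,
$$
\fh_a=\fb^-\oplus k(\ee_1+a\ee_2)
$$
is a Lie subalgebra. It is restricted, since the matrix $\ee_1+a\ee_2$ has zero
$p$-th power. It is stable under $U^-$ and under the torus
$S=\ker(\omega_1-\omega_2)$. Let $J_a$ be the subgroup of height one with Lie
algebra $\fh_a$. For $a\ne0$, the horospherical subgroup $J_aU^-$ is not
normalized by $T$.

Let $y_1,y_2:U^-\to\bG_a$ be the coordinates along the negative simple roots.
Put $y=y_1+y_2$, $U'=\ker y$, and
$$
H'_a=J_aU',\qquad H_a=SH'_a .
$$
The group $H_a$ has reduced part $SU'$ and Lie algebra $\fh_a$. It is spherical,
since $S$ has a dense orbit in $U^-/U'$.

Suppose that $gH_ag^{-1}=H_b$. Then $g$ normalizes $U'$, which contains a
regular unipotent element; so $g\in B^-$. The $T$-component of $g$ preserves
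$\ker y$, so $\alpha_1$ and $\alpha_2$ agree on it. Thus $g$ normalizes $\fh_a$,
and $a=b$. So \emph{the spherical subgroups $H_a$ are pairwise non-conjugate}.

All of them lie in the product $H$ of $SU'$ with the Frobenius kernel of $G_0$.
Embed $G_0/H$ in some $\bP(V)$, and normalize its closure in the fields
$k(G_0/H_a)$. This gives \emph{infinitely many spherical varieties over the same
$\bP(V)$, pairwise non-isomorphic as $G_0$-varieties}.

\section{Moduli}

\subsection{Existence of a proper moduli space}

Let $A$ be a Noetherian ring, $G$ a split reductive group over $A$, and $V$ a
$G$-module which is free of finite rank. We write $A[V]=\Sym(V^*)$.

\begin{definition}
A \emph{family of multiplicity-free varieties over} $\bP(V)$, with base an
$A$-scheme $S$, consists of a flat proper morphism $\pi:\cX\to S$ of finite
presentation, an action of $G_S$ on $\cX$, and a finite equivariant morphism
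$f:\cX\to\bP(V)_S$, such that every geometric fiber, polarized by
$\cL=f^*\cO(1)$, is a multiplicity-free variety. These families form a stack
$\cM=\cM_{\bP(V)}$.
\end{definition}

\begin{proposition}\label{proper}
The stack $\cM$ is algebraic, and its connected components are proper over $A$
with finite diagonal. Hence it has a coarse moduli space $M=M_{\bP(V)}$, whose
connected components are proper.
\end{proposition}

\begin{proof}
Consider flat families of geometrically reduced schemes, finite over $\bP(V)$.
The Hilbert polynomial and the total degrees of the components of each
dimension are locally constant. When they are fixed, the families form a proper
algebraic stack $\cB$ with finite diagonal \cite[Theorem 0.4]{AK}. Let $\cB^G$
be the stack of such families together with a $G$-action making $f$
equivariant. We claim that $\cB^G\to\cB$ is finite.

Choose $n$ such that $L^n$ is very ample without higher cohomology for all
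points of $\cB$, and put $\cE=\pi_*\cL^n$. An action on $\cX$ amounts to a
$G$-module structure on $\cE$ such that
$\cX\subseteq\bP(\cE^*)\times\bP(V)$ is stable and the map
$\Sym^n(V^*)\to\cE$ is equivariant. The section ring of a fiber is reduced and
integral over $\Sym(V^*)$. So the weights of $\cE$ lie in a fixed finite set,
namely, the weights in $n$ times the convex hull of those of $V^*$.

The module $\bZ[G]$ has a filtration whose quotients are dual Weyl modules, each
occurring finitely often \cite[II.4.20 and Appendix B]{Ja}. By Frobenius
reciprocity, over any ring, a module without the weight $\lambda$ has no
non-zero map to the dual Weyl module of highest weight $\lambda$. Hence the
coaction takes $\cE$ to $\cE\otimes F$, where $F$ is a fixed step of the
filtration. All the required conditions on a map $\cE\to\cE\otimes F$ are
closed. Thus $\cB^G\to\cB$ is affine and of finite type.

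Let $\cX$ be a point of $\cB$ over a discrete valuation ring $O$. As the special
fiber is reduced, the section ring of $\cX$ is the integral closure of $O[V]$ in
the section ring of the generic fiber \cite[Section 2]{AK}. Integral closure
commutes with the smooth base change $G_O\to\Spec O$. So an action on the
generic fiber extends uniquely to $\cX$. Thus $\cB^G\to\cB$ is proper, which
proves the claim.

Connectedness of the fibers is an open and closed condition on $\cB^G$. By Lemma
\ref{special}, multiplicity-freeness is stable under specialization and
generization, so it is open and closed as well. The coarse space exists by
\cite{KM}.
\end{proof}

\begin{remark}
In characteristic zero, being a stable spherical variety with weights in a given
group $\Gamma$ is a condition on the weight set \cite[Section 2.1]{AB2}. It is
open by the vanishing of cohomology in \cite[Section 2.2]{AB2}, and closed by
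\cite[Section 4.2]{AB2}. So $M_{\Gamma,\bP(V)}$ is a union of connected
components of $M$.
\end{remark}

\subsection{Projectivity}

\begin{theorem}\label{projective}
Every connected component $M'$ of $M$ is a projective scheme over $A$.
\end{theorem}

\begin{proof}
Let $\cM'$ be the corresponding component of $\cM$. Choose $n_0>0$ such that
$f_*\cO_X$ is $n_0$-regular for all of its points. We first construct a morphism
from $M'$ to a product of projective spaces, such that $f(X)$ is locally
constant on its fibers.

If $k$ is a field over $A$, then every element of $k[V]^U$ has a power in the
image of $k\otimes A[V]^U$. This follows from (P1), by writing $k$ as a quotient
of a polynomial ring over $A$. Call a weight $\tnu=(n,\nu)$ \emph{good} if
$n\ge n_0$ and, for every geometric point $(X,f)$ of $\cM'$, some element of
$A[V]^U_{\tnu}$ is non-zero on $X$. By Lemma \ref{special}, the set
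$\Sigma=\Sigma(X,L)$ is the same for all points. Let $\tnu\in\Sigma$ have
positive degree. By (P2), an eigenvector of $R(X,L)$ satisfies a homogeneous
integral equation over $k[V]^U$. So for each $X$, some multiple of $\tnu$ is the
weight of an element of $A[V]^U$ which is non-zero on $X$. Being non-zero is an
open condition, preserved by taking powers. By quasi-compactness, all
sufficiently divisible multiples of $\tnu$ are good.

Let $\tnu=(n,\nu)$ be good, and let $s_0,\dots,s_l$ generate the $A$-module
$A[V]^U_{\tnu}$. We claim that for $N$ sufficiently divisible, the $s_j^N$ span
a line subbundle of $\pi_*\cL^{nN}$. We may work over a Noetherian affine base
on which $s_0$, say, is part of a basis of $\pi_*\cL^n$. Write
$s_j=cs_0+\varepsilon$, where $\varepsilon$ has no $s_0$-component. By
multiplicity-freeness, $\varepsilon$ vanishes on all fibers, so
$\varepsilon^e=0$ for some $e$. After tensoring with $\bQ$, the module
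$(\pi_*\cL^n)^U_\nu$ becomes a direct summand of rank one. So $m\varepsilon=0$
for some integer $m>0$. If $m\cdot e!$ divides $N$, then $m$ divides
$\binom Ni$ for $0<i<e$, and $s_j^N=c^Ns_0^N$. This proves the claim.

We thus obtain morphisms $\psi_{\tnu}=[s_0^N:\dots:s_l^N]:M'\to\bP^l$. As
$M'\times M'$ is Noetherian, the product $\psi$ of finitely many of them has the
same fibers, as sets, as the whole collection. Let $F$ be a connected component
of a fiber of $\psi$ over an algebraically closed field $k$. For every good
$\tnu$, the point $[s_0:\dots:s_l]$ takes finitely many values on $F$, hence is
constant. So the elements of $k\otimes A[V]^U_{\tnu}$ which vanish on $X$ do not
depend on $(X,f)\in F$. Taking powers, the same holds for all eigenvectors of
$k[V]$. By Lemma \ref{basic}(i), the image $Y=f(X)$ is constant on $F$.

Let $\theta=(\det\pi_*\cL^{n_0})^{-1}$. A power of $\theta$ descends to $M'$, and
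we show that it is ample on $F$. Then it is $\psi$-ample, because $\psi$ is
proper, and the theorem follows.

For each of the finitely many orbits $Gy$ in $Y$, consider the normalization of
$\overline{Gy}$ in $k(G/G_y^\circ)$. Given $(X,f)\in F$, each component of $X$
has a dense orbit, which is finite over some $Gy$. So this component is
dominated over $Y$ by one of our normalizations. The number of components of $X$
is bounded. Hence there are finitely many reduced $G$-schemes $\hat Y$, with
finite $G$-morphisms $g:\hat Y\to\bP(V)$, such that each $f_*\cO_X$ embeds in one
of the $g_*\cO_{\hat Y}$ as a $G$-stable subalgebra.

The $G$-stable subalgebras $\cA\subseteq g_*\cO_{\hat Y}$ with the given Hilbert
polynomial form a closed subscheme of a Quot scheme. They are all reduced. So
those which define points of $\cM'$ form a projective scheme $\cQ$, with a
morphism to $\cM'_k$. Since $\cA(n_0)$ is globally generated, the map
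$$
\cA\mapsto H^0(\cA(n_0))\subseteq H^0(\hat Y,g^*\cO(n_0))
$$
from $\cQ$ to a Grassmannian is injective. The pull-back of the Pl\"ucker bundle
is $\theta$, which is therefore ample on $\cQ$. So the morphisms $\cQ\to M'_k$
are finite, and their images cover $F$. Since ampleness on a proper algebraic
space can be checked on a finite cover, the proof is complete.
\end{proof}

\subsection{The main part}

Let $\cM^{\sph}$ and $M^{\sph}$ be the open subsets where $X$ is normal, that
is, spherical.

\begin{lemma}\label{bounded}
The scheme $M^{\sph}$ is of finite type over $A$.
\end{lemma}

\begin{proof}
It suffices to show that only finitely many Hilbert polynomials occur. A
spherical variety over $\bP(V)$, defined over an algebraically closed field $k$,
is the normalization of an orbit closure $\overline{Gy}$ in $k(G/H)$, where
$G_y^\circ\subseteq H\subseteq G_y$. Given an integral base, the formation of
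reduced neutral components, of quotients and of normalizations can be carried
out at the geometric generic point. The result descends to a finite extension
of the function field, and spreads out to a flat family over a finite cover of
a dense open subset, compatibly with passing to geometric fibers.

By Noetherian induction on $\bP(V)$, the finite schemes $G_y/G_y^\circ$ are
therefore fibers of finitely many flat families with bases of finite type. The
subschemes $H/G_y^\circ$ form constructible subsets of the relative Hilbert
schemes. A second Noetherian induction puts the normalizations into finitely
many flat families with bases of finite type.
\end{proof}

From now on, $A=k$ is an algebraically closed field. The \emph{main part}
$M^{\main}$ is the closure of $M^{\sph}$, with its reduced structure. It is a
projective scheme and a union of irreducible components of $M$. Its points are
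the spherical varieties over $\bP(V)$ and their stable limits.

For a multiplicity-free polarized variety $(X,L)$, let
$$
W(X,L)\subseteq\Hom^G(V^*,H^0(X,L))
$$
be the open subset of maps with base-point-free image. There is a natural
morphism $W(X,L)\to\cM$. Its image in $M$ is the set of points whose polarized
$G$-variety is isomorphic to $(X,L)$. In particular, this set is constructible.

\begin{theorem}\label{finite}
If $p\ge5$, then only finitely many isomorphism classes of polarized
$G$-varieties occur in $M^{\main}$.
\end{theorem}

\begin{proof}
We may assume that $k$ is uncountable. Then any partition of the $k$-points of a
scheme of finite type into countably many non-empty constructible subsets is
finite.

Let $(X,L)$ be a polarized spherical variety, and $\tG/\tH$ the open orbit of its
cone. By Lemma \ref{basic}(ii), $R(X,L)$ is the integral closure in $k(\tG/\tH)$
of the algebra generated by the translates of finitely many eigenvectors. These
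are determined by their weights, up to scalars. So by Theorem \ref{rigid}(ii)
there are countably many $(X,L)$. By Lemma \ref{bounded}, finitely many of them
occur in $M^{\sph}$.

Therefore each point $\xi$ of $M^{\main}$ lies in the closure of the image of
$W(X,L)$, for one of finitely many spherical $(X,L)$. Fix the latter, and put
$R=R(X,L)$, $O=k[[t]]$, $K=k((t))$. By properness, $\xi$ is the special fiber of
a family over $O$ whose generic fiber is given by some $w\in W(X,L)(K)$. As in
the proof of Proposition \ref{proper}, the section ring $\cR$ of this family is
the integral closure of the image of $w:O[V]\to K\otimes R$.

Choose eigenvectors $u_1,\dots,u_m$ for $\tG$ which generate $k[V]^U$. Since $R$
is multiplicity-free, $w(u_j)=c_jr_j$, where $c_j\in K$ and $r_j\in R$ does not
depend on $w$. By Lemma \ref{basic}(ii), $\cR$ is the integral closure of the
$O$-algebra generated by the $G$-translates of the $c_jr_j$. This algebra
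depends only on the orders $\ord c_j\in\bZ\cup\{\infty\}$. So countably many
polarized varieties arise as special fibers. As $M^{\main}$ is of finite type,
their number is finite.
\end{proof}

\begin{theorem}\label{rational}
If $p\ge5$, then every irreducible component of $M^{\main}$ is rational.
\end{theorem}

\begin{proof}
By Theorem \ref{finite}, a component $N$ of $M^{\sph}$ contains the image of some
$W=W(X,L)$ as a dense subset. The group scheme $D=\Aut^G(X,L)$ acts faithfully on
the open orbit $\tG/\tH$ of the cone. So it is a subgroup of $N_{\tG}(\tH)/\tH$,
and is diagonalizable by Theorem \ref{rigid}(i). For the same reason, all
stabilizers of $\cM^{\sph}$ are diagonalizable. This stack is thus tame, so the
direct image of quasi-coherent sheaves to $M^{\sph}$ is exact \cite{AOV}. Hence
the reduced scheme $N$ is the coarse space of the corresponding reduced substack
$\cN$.

Over any base, the isomorphisms between the families defined by two points of
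$W$ are the elements of $D$ taking one point to the other. So $[W/D]\to\cN$ is a
dominant monomorphism. By generic flatness, it is an isomorphism over a dense
open substack. Thus $k(N)=k(W)^D$. Now $W$ is open in a vector space on which
$D$ acts diagonally. The field of invariants is generated by a lattice of
Laurent monomials, so it is purely transcendental.
\end{proof}

\begin{corollary}\label{polytopes}
Assume $p\ge5$. Up to $G$-isomorphism, there are only finitely many

\smallskip\noindent
(i) spherical orbits in a given $\bP(V)$;

\smallskip\noindent
(ii) affine spherical varieties with a given weight monoid;

\smallskip\noindent
(iii) polarized spherical varieties whose moment polytope lies in a given
bounded subset $\Theta$ of $\Lambda_\bR$.
\end{corollary}

\begin{proof}
(i) Apply Theorem \ref{finite} to the normalizations of the orbit closures.

(ii) Let $\lambda_1,\dots,\lambda_r$ generate the monoid. By Lemma
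\ref{basic}(ii), the variety is finite over $E=\bigoplus\Delta(\lambda_i)^*$. So
it is one of the finitely many $G$-stable open subsets of a spherical variety
over $\bP(E\oplus k)$.

(iii) We need a power of $L$, depending only on $\Theta$, which is globally
generated. Let $r$ be the rank of $X$, and $l$ the number of positive roots not
orthogonal to the moment polytope. Choose an eigenvector in some $H^0(X,L^n)$
whose weight $\lambda$ is orthogonal to none of these roots. It gives a rational
$G$-map from $X$ to $\bP(\Delta(\lambda)^*)$. The unique closed orbit in this
space contains a $U$-orbit of dimension $l$. So the general $U$-orbit in $X$ has
dimension at least $l$, and $d=\dim X\ge r+l$.

The weights of $H^0(X,L^n)^U$ lie in $n\Theta$ and in a single coset of
$\Lambda(X)$. By (\ref{hull}) and Weyl's dimension formula, we get for
$n\to\infty$
$$
(1+o(1))\frac{n^d}{d!}\le\dim H^0(X,L^n)\le
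(\kappa+o(1))\frac{n^{r+l}}{\operatorname{covol}\Lambda(X)},
$$
where $\kappa$ depends only on $G$ and $\Theta$. As $d\le\dim G$, the covolume of
$\Lambda(X)$ is bounded. Hence a fixed integer $e>0$ kills the torsion of
$\Lambda/\Lambda(X)\simeq\tLambda/\Lambda(\tX)$.

Let $Y$ be a closed orbit in $X$, and $\mu\in\Lambda$ the weight of $L$ at its
$B^-$-fixed point. By (P1), some eigenvector $s\in R(X,L)$ of positive degree is
non-zero on $Y$. Its weight is a multiple of $(1,\mu)$. Thus $\mu\in\Theta$, and
$e(1,\mu)$ is the weight of an eigenvector in $k(\tX)$. A power of the latter is
proportional to a power of $s$. By normality, it is a section of $L^e$, non-zero
on $Y$. So $(X,L^e)$ underlies a variety over $\bP(V)$, where $V^*$ is the sum
of the $\Delta(\lambda)$ for all dominant $\lambda\in e\Theta$. This leaves
finitely many choices for $(X,L^e)$. The same holds for $(X,L)$, since the
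equivariant Picard group of a spherical variety is finitely generated.
\end{proof}

\begin{remark}\label{orbits}
If $V$ is semi-simple, then the image of any element of $W(X,L)$ lies in the
socle of $H^0(X,L)$. This socle has no repeated simple summand, so $W(X,L)$
consists of finitely many $\GL(V)^G$-orbits. For $p\ge5$, it follows that
$M^{\main}$ contains only finitely many orbits of $\Aut^G\bP(V)$.

For general $V$ this fails in every characteristic $p>0$. Let $G=\SL(2)^3$ and
$\lambda=(p,p,p)$. If $v\in\Delta(\lambda)$ is a highest weight vector, then each
$\ff_iv$ is an eigenvector. Choose three distinct lines $\ell_i\subset k^2$, and
let $V$ be the quotient of $\Delta(\lambda)\otimes k^2$ by the submodule
generated by the $\ff_iv\otimes\ell_i$. Then $V_\lambda=k^2$, and $\ell_i$ is the
kernel of $\ff_i$ on this space. So $\GL(V)^G$ acts trivially on
$\bP(V_\lambda)$. Each point of this line defines a finite morphism
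$G/B\to\bP(V)$, and these lie in distinct orbits.
\end{remark}

\section{Non-rational components}

\subsection{A criterion}

In this section $p>0$. We show that both restrictions in Theorem \ref{rational}
are needed.

\begin{theorem}\label{murphy}
Let $C$ be an irreducible variety over $k$. There exist $G$, $V$ and an
irreducible component $N$ of $M_{\bP(V)}$ which admits a dominant rational map
to a Frobenius twist of $C$. If $p=2$ or $3$, one may take $N$ in the main part.
For any $p$, one may take $N$ to contain a point $(X,f)$ where $X$ is a product
of varieties with simple normal crossings.
\end{theorem}

For example, if $C$ is an elliptic curve, then $N$ is not unirational.

We may assume that $C$ is closed in $\bA^n$ and lies in no coordinate hyperplane.
Let $\Omega$ be an algebraic closure of $k(C)$, and
$b=(b_1,\dots,b_n)\in C(\Omega)$ the generic point. Any $G_\Omega$-module is also
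a rational $G$-module over $k$. The theorem follows from the next proposition,
applied to the two examples of Section \ref{ex:components}.

\begin{proposition}\label{criterion}
Let $(X,L)$ be a multiplicity-free polarized $G_\Omega$-variety with $L$ globally
generated, and let $h\in H^0(X,L)$ be an eigenvector. Assume that $H^0(X,L)$ has
a finite-dimensional $G$-submodule $D$ over $k$, containing $h,b_1h,\dots,b_nh$,
such that every $k$-linear $G$-map $\psi:D\to H^0(X,L)$ satisfies
\begin{equation}\label{linear}
\psi(b_ih)=b_i\psi(h)\qquad(i=1,\dots,n).
\end{equation}
Then there are a $G$-module $V$ over $k$ and a finite $G$-morphism
$f:X\to\bP(V)_\Omega$ such that every irreducible component of $M_{\bP(V)}$
through $(X,f)$ dominates a Frobenius twist of $C$.
\end{proposition}

\begin{proof}
Enlarging $D$, we may assume that it spans $H^0(X,L)$ over $\Omega$. Let $D'$ be
the quotient of $D$ by the submodule generated by $h$ and the $b_ih$. Choose a
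basis $\psi_1,\dots,\psi_l$ of the $\Omega$-vector space $\Hom^G(D',H^0(X,L))$.
By multiplicity-freeness and (\ref{linear}), $\Hom^G(D,H^0(X,L))$ has dimension
$l+1$. Let $C$ be defined by equations of degree at most $d$, and put
$$
V^*=\Big(\sum_{\deg m\le d}m(b)D\Big)\oplus (D')^{\oplus l},
$$
where $m$ runs over monomials and the sum is taken in $H^0(X,L)$. The inclusion
of the first summand and the maps $\psi_j$ define $f$.

Let $\cN$ be a reduced irreducible component of $\cM$ through $(X,f)$, with
geometric generic point $(X',f')$. By semicontinuity, $\Hom^G(D,H^0(X',L'))$ has
dimension at most $l+1$. Also, $f'^*h\ne0$, and the restrictions of $f'^*$ to the
$l$ copies of $D'$ remain linearly independent. So the vectors
$(\psi(h),\psi(b_1h),\dots,\psi(b_nh))$, for all $G$-maps $\psi:D\to H^0(X',L')$,
span a single line. As $X'$ is multiplicity-free, there are scalars $\beta_i$
with $\psi(b_ih)=\beta_i\psi(h)$ for all $\psi$. Applying this to the maps
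$f'^*\circ m(b)$, we get by induction
$$
f'^*(m(b)h)=m(\beta)f'^*h\qquad(\deg m\le d).
$$
Since $f'^*$ is $k$-linear, $\beta$ satisfies the equations of $C$.

The ratios $f^*(b_ih)/f^*h$ are regular functions on the open substack of $\cN$
where the pull-back of $h$ is non-zero. We have shown that they map it to $C$.
They send $(X,f)$ to $b$, so this map is dominant. Finally, the coarse space of
$\cN$ is finite and purely inseparable over the corresponding component $N$ of
$M$. So a $p$-power of each ratio is a rational function on $N$.
\end{proof}

\subsection{Examples}\label{ex:components}

In both examples, $D$ is the submodule generated by the finitely many sections
that appear in the argument.

\medskip\noindent
1) \emph{Spherical varieties for $p=2,3$.}

We use the notation of Section \ref{ex:subgroups}, over $\Omega$, with $a\ne0$.
The group $G_0\times S$ acts on $G_0/H'_a$, the torus by right translation. For a
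point $utu^-$ of the big cell of $G_0$, let $x_1,x_2$ be the coordinates of $u$
along the simple roots, $t_i=\alpha_i(t)$, and $y=y(u^-)$. The image of the locus
$y\ne0$ is a dense Borel orbit. Let $o$ be the image of an element of $U^-$ with
$y=1$. As $U^-$ normalizes $H'_a$, the vector field $\ee_1+a\ee_2$ vanishes at
$o$.

Recall that $U$ fixes $\ff_i$ modulo $\fb$, and $U^-$ fixes $\ee_i$ modulo
$\fb^-$. Differentiating left translations, we obtain
$$
\ee_ix_j=\delta_{ij},\qquad \ee_it_j=0,\qquad \ff_iy=t_i .
$$
For right translations, the derivative of $x_j$ along $\ee_i$ is
$\delta_{ij}t_i$. By (\ref{coincidence}), $z=t_2/t_1$ is a $p$-th power. It
follows that the functions
$$
y^p,\qquad t_1^p,\qquad z,\qquad \phi=x_2-azx_1
$$
are right invariant under $U'$ and $\fh_a$. So they are regular functions on the
dense Borel orbit of $G_0/H'_a$.

Now let $G=(G_0\times S)^n$ and $a_i=b_i^{1/p}$. Let $X$ be a normal projective
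equivariant compactification of $\prod_iG_0/H'_{a_i}$. Choose a very ample
$G$-linearized invertible sheaf with an eigenvector section that vanishes outside
the dense Borel orbit. Let $L$ and $s$ be their $p^e$-th powers. We take $e\ge2$
so large that all the sections below are regular. Multiplication by $s$ then
commutes with the operators $\ee_1,\ee_2$ and the divided powers
$\ff_1^{(p)},\ff_2^{(p)}$ of each factor. Let $h$ be the product of $s$ and the
functions $y^p$ of all $n$ factors.

To check (\ref{linear}), we work in the $i$-th factor and write $a=a_i$,
$h=s'y^p$. Consider the eigenvectors $g_j=s'(az)^jt_1^p$ for $0\le j\le p$, and
the sections $\phi_j=g_{j-1}\phi$ for $1\le j\le p$. They satisfy
$$
\ff_1^{(p)}h=g_0,\qquad \ee_2\phi_j=g_{j-1},\qquad \ee_1\phi_j=-g_j,\qquad
\ff_2^{(p)}(b_ih)=g_p .
$$
By multiplicity-freeness, a $k$-linear $G$-map $\psi$ multiplies $h$, $g_j$ and
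$b_ih$ by scalars $c$, $c_j$ and $c'$ in $\Omega$. The first and last relations
give $c_0=c$ and $c_p=c'$. The section
$$
(\ee_1+a\ee_2)\psi(\phi_j)=-c_jg_j+ac_{j-1}g_{j-1}
$$
vanishes at $(o,\dots,o)$. At this point $g_j=ag_{j-1}\ne0$, so $c_j=c_{j-1}$.
Hence $c'=c$, which is (\ref{linear}). As $X$ is spherical, all components
through $(X,f)$ belong to the main part.

\medskip\noindent
2) \emph{Normal crossing varieties for any $p$.}

Let $\SL(2)$ act diagonally on $\bP^1\times\bP^1$, with coordinates $(x,y)$ and
$(x',y')$ such that $\ff x=y$ and $\ff x'=y'$. Put $\delta=xy'-x'y$. The sheaf
$L_0=\cO(2p-1,p+1)$ has the eigenvectors
$$
u=x^{2p-1}x'^{\,p+1},\qquad w=\ff u=u\,\delta/(xx').
$$
Take the product of three copies, under $\SL(2)^3$, and blow up the locus
$\delta_1=\delta_2=\delta_3=0$. Let $L$ be the pull-back of
$L_0\boxtimes L_0\boxtimes L_0$, twisted by minus the exceptional divisor; it is
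ample. The strict transforms $X_i$ of the divisors $\delta_i=0$ are smooth
spherical varieties. They meet transversally along irreducible subvarieties
$X_{ij}$, and have no common point.

Put $X_0=X_1\cup X_2\cup X_3$. For $a\in\Omega^*$, let $L_a$ be the invertible
sheaf on $X_0$ whose sections are the triples $(s_1,s_2,s_3)$ of sections of $L$
on $X_1,X_2,X_3$ such that $s_2=as_1$ on $X_{12}$ and $s_i=s_3$ on $X_{i3}$. The
sections of $L$ which vanish on $X_i$ generate $L$ outside $X_i$. After rescaling
on one component, they are sections of $L_a$. So $L_a$ is globally generated.

An eigenvector in $H^0(X_i,L^N)$ is proportional to the restriction of a Laurent
monomial $\prod_lu_l^{N-d_l}w_l^{d_l}$ with $d_i=0$, and its weight determines
$(d_1,d_2,d_3)$. If also $d_j=0$, this monomial is non-zero on $X_{ij}$. Hence
$(X_0,L_a)$ is multiplicity-free. The eigenvectors
\begin{gather*}
g_1=(0,\;w_1u_2u_3,\;w_1u_2u_3),\qquad g_2=(u_1w_2u_3,\;0,\;u_1w_2u_3),\\
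g_3=(u_1u_2w_3,\;a\,u_1u_2w_3,\;0)
\end{gather*}
of $H^0(X_0,L_a)$ satisfy
$$
\ff_2g_1=\ff_1g_2,\qquad \ff_3g_2=\ff_2g_3,\qquad \ff_1g_3=\ff_3(ag_1),
$$
and these three sections are non-zero. So a $k$-linear equivariant map multiplies
$g_1$, $g_2$, $g_3$ and $ag_1$ by one and the same scalar.

Finally, let $G=\SL(2)^{3n}$ and $X=X_0^n$, polarized by
$L_{b_1}\boxtimes\dots\boxtimes L_{b_n}$, and let $h$ be the product of the
sections $g_1$. Applying the above in each factor gives (\ref{linear}). This
completes the proof of Theorem \ref{murphy}.

\end{document}
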